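\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{microtype}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{quest*}{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CF}{\mathcal F}
\newcommand{\CV}{\mathcal V}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\G}{\mathrm{G}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Topological Anosov flows with no smooth model}
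\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least $37$ we construct a transitive
topological Anosov flow on a closed smooth manifold which is not orbit
equivalent to a smooth Anosov flow, even after passing to a finite
cover. The same construction gives hyperbolic groups with sphere
boundary such that the boundary action of no finite index subgroup can
be conjugated or deformed to a $C^1$ action.
\end{abstract}
\maketitle

\section{Introduction}

Let $\phi$ be a continuous flow without fixed points on a closed
manifold $B$. We say that $\phi$ is a \emph{topological Anosov flow} if
there are two topologically transverse foliations $\CF^s$ and $\CF^u$,
whose leaves are unions of orbits and meet along orbits, with the
following properties. Below, $h$ denotes an increasing homeomorphism
of $\R$.
\begin{itemize}
\item[(A1)] If $x$ and $y$ lie on the same leaf of $\CF^s$ (resp.\
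  $\CF^u$), then for some $h$ we have $d(\phi_tx,\phi_{h(t)}y)\to0$ as
  $t\to+\infty$ (resp.\ $t\to-\infty$).
\item[(A2)] There is $\epsilon>0$ such that if $h(0)=0$ and
  $d(\phi_tx,\phi_{h(t)}y)<\epsilon$ for all $t\ge0$ (resp.\ $t\le0$),
  then $y$ lies on the local leaf of $\CF^s$ (resp.\ $\CF^u$) through
  $x$.
\end{itemize}
The flow is \emph{transitive} if it has a dense orbit. By a \emph{smooth
Anosov flow} we mean the flow of a nowhere vanishing $C^1$ vector field
$Z$ which preserves a splitting $TB=E^s\oplus\R Z\oplus E^u$, uniformly
contracting $E^s$ and expanding $E^u$. Such a flow satisfies (A1) and
(A2). So does any flow which is \emph{orbit equivalent} to it, meaning
that some homeomorphism carries the oriented orbits of one flow to those
of the other.

The \emph{smoothing problem} asks whether every topological Anosov flow
is orbit equivalent to a smooth one. It arises from Fried's surgery
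\cite{Fried} and from the study of partially hyperbolic diffeomorphisms
\cite{BW}; see \cite[Section~3]{Martinchich} for the question in
arbitrary dimension. Shannon \cite{Shannon} proved that the answer is
positive for transitive flows in dimension $3$. In higher dimensions,
Fenley--Mann--Potrie \cite{FMP} have recently found new Anosov flows by
first building topological ones and then smoothing them. We show that
in general the answer is negative:

\begin{thm}\label{flows}
For every $n\ge19$ there is a transitive topological Anosov flow $\phi$
on a closed smooth manifold $B$ of dimension $2n-1$ such that neither
$\phi$ nor its lift to any finite cover of $B$ is orbit equivalent to a
smooth Anosov flow.
\end{thm}

The smooth flow is allowed to live on any smooth manifold homeomorphic
to the cover. Like Shannon, we impose no differentiability on $\phi$.
Some authors, as in \cite{Martinchich}, also ask that $\phi$ be
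generated by a continuous vector field, and we do not claim this for our
examples.

Here is an outline of the proof. The flow $\phi$ is the geodesic flow of
a hyperbolic group $\Gamma=\pi_1(M)$, where $M$ is a closed
nonpositively curved PL manifold and $\partial\Gamma$ is a sphere. The
action of $\Gamma$ on $\partial\Gamma$ defines a flat sphere bundle over
$M$. If $\phi$ had a smooth model, its unstable bundle would make the
vertical tangent microbundle of this sphere bundle into a vector bundle.
But the sphere at infinity bounds the universal cover of $M$, and this
forces the vertical microbundle to have the same smoothing obstruction
as $M$. We arrange for the obstruction to have order $2$, using the
exotic $8$--sphere. It then cancels in the tangent bundle of $B$, to
which the stable and unstable directions contribute equally. It survives
in finite covers because it is carried by a subgroup of $\Gamma$ which
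dies in every finite quotient.

The obstruction depends only on the fiber homotopy type of the sphere
bundle, so it also constrains the boundary action itself. This action
is real analytic for a cocompact lattice of rank one. It is conjugate to
a $C^1$ action for the fundamental group of a closed manifold with
strictly $\frac14$--pinched negative curvature, by Hirsch--Pugh
\cite{HP}. Mann--Manning \cite{MM} proved that it is topologically
stable for every hyperbolic group with sphere boundary. In our examples
it is far from all differentiable actions:

\begin{thm}\label{actions}
For every $n\ge19$ there is a torsion-free hyperbolic group $\Gamma$
with $\partial\Gamma\cong\Sph^{n-1}$ and with the following property.
Let $\Gamma'\subset\Gamma$ have finite index and let $\rho$ be any
action of $\Gamma'$ on $\Sph^{n-1}$ by $C^1$ diffeomorphisms. Then there
is no equivariant map of degree $\pm1$, in either direction, between
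$\rho$ and the boundary action. Moreover, the two actions lie in
different connected components of $\Hom(\Gamma',\Homeo(\Sph^{n-1}))$.
\end{thm}

Non-smoothable aspherical manifolds go back to Davis--Hausmann \cite{DH}
and Davis--Januszkiewicz \cite{DJ}. Examples whose fundamental group is
hyperbolic with sphere boundary were given by
Bartels--L\"uck--Weinberger \cite{BLW}. Our manifold $M$ comes from a
relative hyperbolization in the manner of Hu \cite{Hu}, carried out with
hyperbolic pieces as in Charney--Davis \cite{CD}; compare
\cite{DJW,Belegradek}. To control finite covers we use the recent
discovery that hyperbolic groups need not be residually finite
\cite{OpenAI,ST}. The comparison between the sphere at infinity and the
tangent bundle was used to obstruct smooth actions by
Bestvina--Church--Souto \cite{BCS}, for the Euler class of a surface,
and by Tshishiku \cite{Tshishiku}, for characteristic classes of locally
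symmetric spaces. Lemma~\ref{infinity} below is a version of it for
microbundles.

Our argument only rules out smooth flows with the same orbits as $\phi$,
and it says nothing in low dimensions.

\begin{quest*}
Do the manifolds of Theorem~\ref{flows} carry any smooth Anosov flow?
What is the smallest dimension in which the smoothing problem has a
negative answer?
\end{quest*}

\section{Some facts about microbundles}

All base spaces in this section have the homotopy type of a finite
complex. Stable vector bundles, PL microbundles, topological
microbundles and spherical fibrations are classified by the spaces
\[B\Or\to B\PL\to B\Top\to B\G.\]
Whitney sum makes these into maps of infinite loop spaces \cite{BV}; see
\cite{MadMil} for an account. In particular, there are infinite loop
spaces $B(\Top/\Or)$ and $B(\G/\Or)$, and compatible fibrations
\[B\Or\to B\Top\to B(\Top/\Or),\qquad B\Or\to B\G\to B(\G/\Or).\]
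Thus a topological microbundle $\mu$ over $Y$ has a class
\[\theta(\mu)\in[Y,B(\Top/\Or)]\]
in an abelian group. This class is natural and additive, and it vanishes
exactly when $\mu$ is stably a vector bundle. Likewise, a spherical
fibration $S$ over $Y$ has a class $\bar\theta(S)\in[Y,B(\G/\Or)]$ which
depends only on its stable fiber homotopy type. We write
$\bar\theta(\mu)$ for the class of the spherical fibration of $\mu$; it
is the image of $\theta(\mu)$.

We denote by $\tau_M$ the tangent microbundle of a topological manifold
$M$. The following is proved in \cite[Essays IV and V]{KS}.

\begin{named}{Kirby--Siebenmann theorem}
A closed topological manifold $M$ of dimension at least $5$ admits a
smooth structure if and only if $\theta(\tau_M)=0$.
\end{named}

All our obstructions are pulled back from a single example.

\begin{lem}\label{exotic}
There is a PL microbundle $\zeta$ over $\Sph^9$ with $2\theta(\zeta)=0$
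and $\bar\theta(\zeta)\ne0$.
\end{lem}

\begin{proof}
The group $\pi_8(\PL/\Or)$ is the group of homotopy $8$--spheres, which
has order $2$ \cite{KM}. Its generator maps to zero in
$\pi_8(B\Or)=\Z$, so it is the image of some $\zeta\in\pi_9(B\PL)$. The
classes $\theta(\zeta)$ and $\bar\theta(\zeta)$ are the images of this
generator in $\pi_8(\Top/\Or)$ and $\pi_8(\G/\Or)$. The map
$\pi_8(\PL/\Or)\to\pi_8(\G/\Or)$ is injective because $\pi_9(\G/\PL)=0$
\cite{MadMil}.
\end{proof}

A fiber bundle $S\to Y$ with manifold fibers has a \emph{vertical
microbundle} $\nu$ over $S$, given by the diagonal $S\to S\times_YS$ and
the projection to the first factor. If $s$ is a section, then $s^*\nu$
is the microbundle $Y\overset{s}\to S\to Y$.

\begin{lem}\label{section}
Let $S\to Y$ be a bundle with fiber $\Sph^m$ over a finite complex, and
let $s$ be a section. Then $\bar\theta(S)=\bar\theta(s^*\nu)$. If $S$ is
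a flat bundle whose holonomy consists of $C^1$ diffeomorphisms, then
$\bar\theta(S)=0$.
\end{lem}

\begin{proof}
By Kister's theorem \cite{Kister}, some open neighborhood $V$ of $s(Y)$
is an $\R^m$--bundle over $Y$. Its fiberwise one-point compactification
$V^+$ represents the stable spherical fibration of $s^*\nu$. The
collapse map $S\to V^+$ has degree $\pm1$ on every fiber, so it is a
fiber homotopy equivalence by Dold's theorem \cite{Dold}. This proves
the first claim.

In the $C^1$ case, let $E\to Y$ be the vector bundle of tangent spaces
to the fibers along $s$. Locally over $Y$, charts give fiberwise $C^1$
maps from a neighborhood of $s(Y)$ to $E$ which take $s$ to the zero
section and have derivative $\Id$ along $s$. These conditions are
convex, so a partition of unity gives such a map over all of $Y$. By the
inverse function theorem it is an isomorphism of microbundles
$s^*\nu\cong E$.
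\end{proof}

\section{A manifold with no smoothable finite cover}\label{construction}

We call a space \emph{nonpositively curved} if it is locally CAT(0). The
goal of this section is to build the manifold used in both theorems.

\begin{prop}\label{manifold}
For every $n\ge19$ there is a closed connected PL $n$--manifold $M$,
with a nonpositively curved piecewise Euclidean metric and hyperbolic
fundamental group, and a map $j\colon Y\to M$ from a finite
$9$--dimensional complex, such that
\begin{itemize}
\item[(a)] $2\theta(\tau_M)=0$,
\item[(b)] $j^*\bar\theta(\tau_M)\ne0$, and
\item[(c)] $j$ lifts to every finite cover of $M$.
\end{itemize}
\end{prop}

We will twice need to replace a hyperbolic metric by a piecewise
Euclidean one. This is done by the following result of \cite{CDM}.

\begin{named}{Charney--Davis--Moussong theorem}
View $\Hyp^n$ as a hyperboloid in Minkowski space, and consider the
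convex hull of an orbit of a cocompact lattice. Its boundary is a
locally finite union of compact spacelike polytopes, the induced
piecewise Euclidean metric is CAT(0), and radial projection is an
equivariant homeomorphism onto $\Hyp^n$.
\end{named}

Most of the work lies in the next lemma, which closes up a thickening of
a complex while keeping track of the smoothing obstruction.

\begin{lem}\label{closing}
Let $K$ be a finite connected nonpositively curved piecewise Euclidean
complex with hyperbolic fundamental group, embedded as a subpolyhedron
of a PL $n$--manifold $P$ without boundary. Then $K$ is contained in a
closed connected PL $n$--manifold $M$ with a nonpositively curved
piecewise Euclidean metric and hyperbolic fundamental group. Moreover,
there is a retraction $r\colon M\to K$ with
\[\theta(\tau_M)=r^*\theta(\tau_P|_K).\]
\end{lem}

\begin{proof}
We first define $M$ and then check its properties one at a time.
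\medskip

\noindent\textbf{Step 1.} The construction.
\medskip

Triangulate $P$ so that $K$ is a full subcomplex made of Euclidean
simplices. Let $\CV$ be the finite set of simplices of $P$ which meet
$K$ but are not contained in it. For $v\in\CV$, the intersection
$K_v=v\cap K$ is a simplex, and we call $c(v)=\dim v\in\{1,\dots,n\}$
the \emph{color} of $v$. A \emph{chain} is a possibly empty subset
$\alpha\subset\CV$ which is totally ordered by inclusion. Its elements
have distinct colors. Put $K_\alpha=\bigcap_{v\in\alpha}K_v$, with
$K_\emptyset=K$.

Star the simplices of $\CV$ at their barycenters, in order of decreasing
dimension. In the resulting subdivision $P'$, the simplices which meet
$K$ are the joins $\sigma*\alpha$ of a simplex $\sigma\subset K_\alpha$
with the barycenters of a chain $\alpha$. Using join coordinates, we can
therefore identify an open neighborhood of $K$ in $P$ with
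\[U=\bigcup_\alpha K_\alpha\times[0,\infty)^\alpha\ \subset\
K\times[0,\infty)^{\CV}.\]
Define $g\colon U\to[0,\infty)^n$ by $g_i(k,t)=\sum_{c(v)=i}t_v$.

Next, the automorphisms over $\Z[\sqrt2]$ of the form
$x_1^2+\dots+x_n^2-\sqrt2x_0^2$ give a cocompact lattice acting on
$\Hyp^n$. It contains the reflections $s_1,\dots,s_n$ which change the
signs of $x_1,\dots,x_n$. Let $A$ be the quotient of $\Hyp^n$ by a
torsion-free normal subgroup of finite index. The $s_i$ induce distinct
commuting involutions of $A$. Let $H_i\subset A$ be the image of the
hyperplane $\{x_i=0\}$. It is a component of the fixed set of $s_i$,
hence a closed embedded totally geodesic hypersurface. Distinct
commuting reflections have orthogonal mirrors, so near every point the
$H_i$ are arranged like coordinate hyperplanes.

Cutting $A$ open along all the $H_i$ gives a compact smooth manifold
with corners $W$, with faces $\partial_1W,\dots,\partial_nW$. For $x\in
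W$ and $I\subset\{1,\dots,n\}$ put
\[I(x)=\{i\mid x\notin\partial_iW\},\qquad
W_I=\{x\in W\mid I(x)\subset I\}.\]
The set $W_\emptyset$ is finite and nonempty. Enlarge $W$ by an external
collar to a smooth manifold $W^+$ without boundary, and choose defining
functions for the faces. These form a smooth map $f\colon W^+\to\R^n$
such that $W=f^{-1}([0,\infty)^n)$, the face $\partial_iW$ is
$W\cap\{f_i=0\}$, and the $df_i$ with $i\notin I(x)$ are independent at
each $x\in W$. We set
\[M=\{(u,x)\in U\times W^+\mid g(u)=f(x)\}.\]

A point of $M$ amounts to a triple $(k,\alpha,x)$, where $x\in W$, the
chain $\alpha$ has color set $c(\alpha)=I(x)$, and $k\in K_\alpha$. We
call $\alpha$ the chain of the point. The chains of all nearby points
contain $\alpha$. The space $M$ is the union of the compact
\emph{pieces}
\[M_\beta=\{(k,\alpha,x)\in M\mid\alpha\subset\beta,\ k\in K_\beta\}
\cong K_\beta\times W_{c(\beta)},\]
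and $M_\beta\cap M_{\beta'}=(K_\beta\cap K_{\beta'})\times
W_{c(\beta\cap\beta')}$. Identify $K$ with one component of
$M_\emptyset=K\times W_\emptyset$, and replace $M$ by the component
containing it. The retraction is $r(k,\alpha,x)=k$.

We use two nonpositively curved metrics on $A$, both invariant under the
$s_i$. The first is the hyperbolic metric. The second is the piecewise
Euclidean metric given by the Charney--Davis--Moussong theorem for an
orbit of the whole lattice. Each of them induces product metrics on the
pieces, and hence a path metric on $M$. Hyperplanes in $\Hyp^n$ are cut
out by linear equations, so in the second case we may subdivide the
cells of $A$ along the $H_i$, and $M$ becomes a piecewise Euclidean
complex. This is the metric in the statement. The first metric only
serves to prove hyperbolicity.
\medskip

\noindent\textbf{Step 2.} $M$ is a PL manifold and
$\theta(\tau_M)=r^*\theta(\tau_P|_K)$.
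\medskip

Let $(k,\alpha,x)\in M$, put $I=I(x)$, and let $\sigma$ be the simplex
of $K$ containing $k$ in its interior. In the Klein model the cells of
$A$ are convex polytopes and the $H_i$ are hyperplanes. So near $x$ the
polyhedron $W$, with its faces, is PL equivalent to
$\R^I\times[0,\infty)^{I^c}$. Hence $M$ is locally PL equivalent to $U$,
with its product cells, near an interior point of the cell
$\sigma\times[0,\infty)^\alpha$. The link of this cell is the link of
$\sigma*\alpha$ in $P'$, which is a PL sphere of dimension
$n-\dim\sigma-|\alpha|-1$. Thus $M$ is a closed PL $n$--manifold.

Now consider the map $q\colon U\times W^+\to\R^n$ given by
$q(u,x)=g(u)-f(x)$. Near our point, $U$ is a product $T\times\R^I$ in
which the $g_i$ with $i\in I$ are the coordinates of $\R^I$, while the
other $g_i$ depend only on $t\in T$. Complete the $f_i$ with $i\notin I$
to a chart of $W^+$ by coordinates $y\in\R^{|I|}$. Then $(t,y,q)$ is a
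local homeomorphism to $T\times\R^{|I|}\times\R^n$. Indeed, from it we
recover continuously first the $f_i$ with $i\notin I$, hence the point
of $W^+$, and then the $g_i$ with $i\in I$. So $q$ is a topological
submersion near $M$.

A compact fiber of a topological submersion has a product neighborhood
\cite[Essay II, \S1]{KS}. Therefore $\tau_M$ is stably the restriction
of $\tau_U\times\tau_{W^+}$. The manifold $W^+$ is smooth and the
projection $M\to U$ is homotopic to $r$, so the formula follows.
\medskip

\noindent\textbf{Step 3.} Both metrics are nonpositively curved, and the
pieces are locally convex.
\medskip

Fix $(k_0,\alpha_0,x)\in M$. A small closed ball in $A$ about the image
of $x$ is CAT(0) and invariant under the $s_i$ with $i\notin I(x)$. For
such $i$, the wall $H_i$ is convex in the ball, being the fixed set of
an isometry. The two half-balls it bounds are also convex, since folding
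is a $1$--Lipschitz retraction onto either one. So $x$ has a CAT(0)
neighborhood $C$ in $W$ whose faces $C_J=C\cap W_J$, for $J\supset
I(x)$, are convex. Let $m_i(y)$ be the midpoint of $y$ and $s_iy$. The
map $m_i$ is $1$--Lipschitz, and it preserves the other walls and
half-balls because they are convex and $s_i$--invariant. Hence for $i\in
J\setminus I(x)$ it retracts $C_J$ onto $C_{J\setminus\{i\}}$.

Let $D_0$ be a small closed CAT(0) ball about $k_0$ in $K$ which meets
only the simplices containing $k_0$. It meets each of them in a convex
set. Consider triples $(\alpha,D,V)$ where
\begin{itemize}
\item $\alpha$ is a chain containing $\alpha_0$,
\item $D\subset D_0\cap K_\alpha$ is a closed convex set containing
  $k_0$, and
\item $V$ is a set of elements $v\notin\alpha$ such that $k_0\in K_v$
  and $\alpha\cup\{v\}$ is a chain.
\end{itemize}
To such a triple we associate the subset
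\[N(\alpha,D,V)=\bigcup_{\alpha\subset\beta\subset\alpha\cup V}
(D\cap K_\beta)\times C_{c(\beta)}\]
of $M$, where $\beta$ runs over chains, and we give it its path metric.
When $\alpha=\alpha_0$ and $D$ and $V$ are as large as possible, this is
a neighborhood of our point.

For any $v\in V$ there is a $1$--Lipschitz retraction of $N(\alpha,D,V)$
onto $N(\alpha,D,V\setminus\{v\})$, which we call \emph{deleting} $v$.
It is given by $\Id\times m_{c(v)}$ on the terms with $v\in\beta$ and by
the identity on the others. The formula for $M_\beta\cap M_{\beta'}$
shows that these maps agree on overlaps.

We prove by induction on $|V|$ that $N(\alpha,D,V)$ is CAT(0). If $V$ is
empty, it is a product of CAT(0) spaces. Otherwise choose $v\in V$ of
smallest color. Let $V_v$ consist of those $w\in V$ which properly
contain $v$, and put $D_v=D\cap K_v$. Then $N(\alpha,D,V)$ is the union
of
\[N_1=N(\alpha,D,V\setminus\{v\})\quad\text{and}\quad
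N_2=N(\alpha\cup\{v\},D_v,V_v),\]
which meet in $N_0=N(\alpha,D_v,V_v)$. All three are CAT(0) by
induction. The map $\Id\times m_{c(v)}$ retracts $N_2$ onto $N_0$. To
retract $N_1$ onto $N_0$, delete the elements outside $V_v$ and then
apply the nearest point projection $D\to D_v$ to the first coordinate.
This makes sense because $D_v\subset K_w$ for all $w\in V_v$. Both
retractions are $1$--Lipschitz, so $N_0$ is isometrically embedded as a
closed convex subset of $N_1$ and of $N_2$. By Reshetnyak's gluing
theorem \cite[II.11.1]{BH}, the union is CAT(0).

Finally, deleting the elements outside a chain $\beta$ and projecting
the first coordinate to $D\cap K_\beta$ gives a $1$--Lipschitz
retraction onto the single term $(D\cap K_\beta)\times C_{c(\beta)}$.
This shows that the pieces are locally convex.
\medskip

\noindent\textbf{Step 4.} The group $\pi_1(M)$ is hyperbolic.
\medskip

Use the metric on $M$ which comes from the hyperbolic metric on $A$. By
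Step~3 the universal cover $\widetilde M$ is CAT(0), and the components
of the preimage of a piece $M_\alpha$ are convex \cite[II.4.14]{BH}. For
$\alpha=\emptyset$ they are copies of $\widetilde K$. Otherwise they are
products $K_\alpha\times L$ of a simplex with a convex subset
$L\subset\Hyp^{|\alpha|}$. By the flat plane theorem
\cite[III.H.1.5]{BH}, it suffices to show that $\widetilde M$ contains
no isometrically embedded Euclidean plane.

Suppose that $\Pi$ is such a plane, and choose a point $a\in\Pi$ whose
chain $\alpha$ has maximal cardinality. If $\alpha$ were empty, $\Pi$
would lie in a copy of the Gromov hyperbolic space $\widetilde K$. So
$\alpha\ne\emptyset$, and we write $a=(k,x)\in K_\alpha\times L$. Every
point of $K_\alpha\times\{x\}$ has chain $\alpha$. By maximality, every
point of $\Pi\cap(K_\alpha\times\{x\})$ therefore has a neighborhood in
$\Pi$ which is contained in $K_\alpha\times L$.

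In particular, a small disk about $a$ in $\Pi$ lies in $K_\alpha\times
L$. Its projection to $K_\alpha$ takes linearly parametrized geodesics
to linearly parametrized geodesics, so it is affine. By Pythagoras'
theorem, the distance in $L$ between the projections of two points of
the disk is a Euclidean seminorm of their difference. This seminorm is
degenerate, since $L$ contains no Euclidean disk. So some line
$\ell\subset\Pi$ meets $K_\alpha\times\{x\}$ in a nondegenerate segment,
which is compact because $K_\alpha$ is. Near an endpoint of this
segment, $\ell$ is still a geodesic in $K_\alpha\times L$. Its
projection to $L$ has constant speed, and that speed is zero. Hence the
segment extends past its endpoint, which is absurd.
\end{proof}

It remains to choose $K$ and $P$.

\begin{proof}[Proof of Proposition~\ref{manifold}]
Every closed hyperbolic manifold has a stably parallelizable finite
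cover \cite{Sullivan}. Let $Y$ be a closed connected stably
parallelizable hyperbolic $9$--manifold, and give it a nonpositively
curved piecewise Euclidean metric. Take roots of a finite generating set
of $\pi_1(Y)$ and discard repetitions up to conjugacy and inversion.
This gives elements $\gamma_1,\dots,\gamma_l$ which normally generate
$\pi_1(Y)$ and generate pairwise non-conjugate maximal cyclic subgroups.
These subgroups form a malnormal family.

Sandhu--Thom \cite{ST} construct a finite locally CAT($-1$) complex $Q$
of hyperbolic triangles whose fundamental group is not sofic, and hence
not residually finite. Fix $1\ne z\in\pi_1(Q)$ which dies in every
finite quotient. Replace each triangle of $Q$ by the Euclidean triangle
with the same side lengths. This increases all angles, so $Q$ remains
nonpositively curved by the link condition.

For each $i$, take a copy $Q_i$ of $Q$, rescaled so that a closed
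geodesic representing $z$ has the same length as a closed geodesic in
$Y$ representing $\gamma_i$. Join these two geodesics by a flat
cylinder. The resulting $9$--dimensional piecewise Euclidean complex $K$
is nonpositively curved \cite[II.11.13]{BH}. Its fundamental group is
that of a tree of hyperbolic groups with cyclic edge groups. By
malnormality, segments of length $3$ in the Bass--Serre tree have
trivial pointwise stabilizer. So $\pi_1(K)$ is hyperbolic by the
Bestvina--Feighn combination theorem \cite{BF}.

Choose a small open ball in $Y$ which misses the geodesics, and let
$\kappa\colon K\to\Sph^9$ collapse its complement in $K$. Let $\zeta$ be
as in Lemma~\ref{exotic}. When $n>2\dim K$, every stable PL microbundle
over $K$ is the stable tangent microbundle of a compact PL $n$--manifold
homotopy equivalent to $K$ \cite[Proposition~5.1]{Wall}. Apply this to
$\kappa^*\zeta$ and let $P$ be the interior of the resulting manifold.
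By general position, we may take the homotopy equivalence $K\to P$ to be
a PL embedding.

Let $M$ be given by Lemma~\ref{closing} and let $j$ be the inclusion
$Y\subset K\subset M$. Then $\theta(\tau_M)=r^*\kappa^*\theta(\zeta)$,
which gives (a). It also gives
$j^*\bar\theta(\tau_M)=(\kappa|_Y)^*\bar\theta(\zeta)$. Since $Y$ is
stably parallelizable, the Pontryagin--Thom construction provides a
stable right inverse to the degree one map $\kappa|_Y$. So
$(\kappa|_Y)^*$ is injective in every cohomology theory, and (b)
follows. Finally, each $\gamma_i$ is conjugate in $\pi_1(M)$ to the
image of $z\in\pi_1(Q_i)$. Hence $j_*\pi_1(Y)$ dies in every finite
quotient of $\pi_1(M)$ and lies in every subgroup of finite index. This
is (c).
\end{proof}

\section{The sphere at infinity}

For the rest of the paper, $M$ and $j\colon Y\to M$ are as in
Proposition~\ref{manifold}. Let $X$ be the universal cover of $M$, with
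its piecewise Euclidean CAT(0) metric, and put $\Gamma=\pi_1(M)$. This
is a torsion-free hyperbolic group, and $\partial\Gamma$ is the visual
boundary $\partial X$.

Davis--Januszkiewicz \cite[Theorem~3b.2]{DJ} proved that the visual
boundary of a piecewise Euclidean CAT(0) PL $n$--manifold is
homeomorphic to $\Sph^{n-1}$. Moreover, if a closed aspherical manifold
of dimension $n\ge6$ has hyperbolic fundamental group with boundary
$\Sph^{n-1}$, then its universal cover together with this boundary is a
closed ball. This is \cite[Theorem~A]{BLW}, combined with the fact that
such a manifold is determined up to homeomorphism by its fundamental
group \cite{BL}. So $\overline X=X\cup\partial X$ is a closed $n$--ball
with boundary $\partial X$.

Given an action of $\Gamma$ on a manifold $F$, we form the flat bundle
\[p\colon F_\Gamma=(X\times F)/\Gamma\to M\]
and write $\nu(F)$ for its vertical microbundle. When $F$ has no
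boundary, the product decomposition of $X\times F$ gives
\begin{equation}\label{splitting}
\tau_{F_\Gamma}\cong p^*\tau_M\oplus\nu(F).
\end{equation}

\begin{lem}\label{infinity}
We have $\theta(\nu(\partial X))=p^*\theta(\tau_M)$.
\end{lem}

\begin{proof}
The ball bundle $\overline X_\Gamma$ is a compact manifold with interior
$X_\Gamma$ and boundary $(\partial X)_\Gamma$. The diagonal of $X\times
X$ gives a section $\delta$ of $X_\Gamma\to M$ with
$\delta^*\nu(X)=\tau_M$. Since $X$ is contractible, $\delta$ is a
homotopy inverse of $p$. So \eqref{splitting} shows that
$\theta(\tau_{X_\Gamma})=2p^*\theta(\tau_M)$. Pushing the boundary into
the interior along a collar, we obtain
\[\theta(\tau_{(\partial X)_\Gamma})=2p^*\theta(\tau_M).\]
By \eqref{splitting} again, the left side equals
$p^*\theta(\tau_M)+\theta(\nu(\partial X))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{actions}]
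Let $\Gamma'\subset\Gamma$ have finite index, and fix a lift $j'\colon
Y\to X/\Gamma'$ of $j$. For any action $\rho$ of $\Gamma'$ on
$\Sph^{n-1}$ by homeomorphisms, let $S_\rho\to Y$ be the pullback under
$j'$ of the associated flat bundle. It has a section because $\dim Y\le
n-1$. If $\rho$ is a $C^1$ action, then $\bar\theta(S_\rho)=0$ by
Lemma~\ref{section}. For the boundary action $\rho_\infty$,
Lemmas~\ref{section} and~\ref{infinity} give instead
\[\bar\theta(S_{\rho_\infty})=j^*\bar\theta(\tau_M)\ne0.\]
So the two bundles are not fiber homotopy equivalent. An equivariant map
of degree $\pm1$ would induce a fiber homotopy equivalence by Dold's
theorem, and this proves the first claim.

For the second, it is enough to show that the fiber homotopy type of
$S_\rho$ is a locally constant function of $\rho$. Triangulate $Y$ and
trivialize $S_\rho$ over each simplex by lifting its image to $X$. Only
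finitely many elements of $\Gamma'$ occur as transition maps. If $\rho'$
is close enough to $\rho$, we build a fiberwise map $S_\rho\to
S_{\rho'}$ which is uniformly close to the identity in these
trivializations, by induction over the skeleta. Over the vertices take
the identity. Over the boundary of a higher simplex the map already
defined is close to the identity. Extend it along the segments to the
barycenter by interpolating linearly with the identity in $\R^n$ and
projecting back to $\Sph^{n-1}$. The resulting map has degree one on
each fiber, so it is a fiber homotopy equivalence.
\end{proof}

\section{The proof of Theorem~\ref{flows}}

We keep the notation of the previous section, and recall the statement.

\begin{named}{Theorem \ref{flows}}
For every $n\ge19$ there is a transitive topological Anosov flow $\phi$
on a closed smooth manifold $B$ of dimension $2n-1$ such that neither
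$\phi$ nor its lift to any finite cover of $B$ is orbit equivalent to a
smooth Anosov flow.
\end{named}

The flow is a model of Gromov's geodesic flow of $\Gamma$
\cite[\S8.3]{Gromov}. Since $X$ is CAT(0), it can be written down
directly.
\medskip

\noindent\textbf{Step 1.} The flow.
\medskip

Fix $x_0\in X$. For $\eta\in\partial X$, let $b_\eta$ be the Busemann
function with $b_\eta(x_0)=0$; it depends continuously on $\eta$. Let
$\partial^2X$ be the space of ordered pairs of distinct points of
$\partial X$, and let $\Gamma$ act on $\Omega=\partial^2X\times\R$ by
\[\gamma(\xi,\eta,t)=
\big(\gamma\xi,\gamma\eta,t+b_\eta(\gamma^{-1}x_0)\big).\]
The manifold $\Omega$ has dimension $2n-1$ and is homotopy equivalent to
$\Sph^{n-1}$. The action commutes with the flow
$\phi_s(\xi,\eta,t)=(\xi,\eta,t+s)$.

Let $\mathcal GX$ be the space of unit speed geodesic lines
$\ell\colon\R\to X$. The group $\Gamma$ acts on it properly and
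cocompactly. The map
\[\pi\colon\mathcal GX\to\Omega,\qquad
\pi(\ell)=\big(\ell(-\infty),\ \ell(+\infty),\
-b_{\ell(+\infty)}(\ell(0))\big)\]
is continuous and equivariant, and it takes the shift of parameter to
$\phi$. Since $X$ is Gromov hyperbolic, $\pi$ is onto, and all lines
with endpoints in a given compact subset of $\partial^2X$ pass within
bounded distance of $x_0$. It follows that $\pi$ is proper. Hence
$\Gamma$ acts properly and cocompactly on $\Omega$, and it acts freely
because it is torsion-free. We obtain a flow $\phi$ without fixed points
on the closed manifold
\[B=\Omega/\Gamma.\]

Properness of $\pi$ has a further consequence. Suppose that
$t_k\to+\infty$ and that the points $\gamma_k^{-1}(\xi,\eta,t_k)$ stay
in a compact set. If $\pi(\ell)=(\xi,\eta,0)$, then $\gamma_kx_0$ stays
at bounded distance from $\ell(t_k)$, and so it converges to $\eta$.
When $t_k\to-\infty$ it converges to $\xi$. Thus, for any proper metric
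on $\Omega$ invariant under a finite index subgroup of $\Gamma$, we
have:
\begin{itemize}
\item[$(*)$] Two forward half-orbits at bounded Hausdorff distance have
  the same coordinate $\eta$. Two backward half-orbits at bounded
  Hausdorff distance have the same coordinate $\xi$.
\end{itemize}
\medskip

\noindent\textbf{Step 2.} The manifold $B$ is smoothable.
\medskip

The projection $\Omega_\Gamma\to B$ is a bundle with contractible fiber
$X$. So it is a homotopy equivalence, and it pulls $\tau_B$ back to
$\nu(\Omega)$. On the other hand,
$\Omega_\Gamma\to(\partial^2X)_\Gamma$ is a principal $\R$--bundle,
hence trivial, and $(\partial^2X)_\Gamma$ is open in the fiber product
of two copies of $(\partial X)_\Gamma$. Writing
$\xi,\eta\colon\Omega_\Gamma\to(\partial X)_\Gamma$ for the two
projections, we see that $\nu(\Omega)$ is the sum of $\xi^*\nu(\partial
X)$, $\eta^*\nu(\partial X)$ and a trivial line. By Lemma~\ref{infinity}
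and Proposition~\ref{manifold}(a),
\[\theta(\nu(\Omega))=2p^*\theta(\tau_M)=0.\]
So $\theta(\tau_B)=0$, and $B$ has a smooth structure by the
Kirby--Siebenmann theorem. Fix one, together with a Riemannian metric.
\medskip

\noindent\textbf{Step 3.} $\phi$ is a transitive topological Anosov
flow.
\medskip

The level sets of $\eta$ and of $\xi$ in $\Omega$ descend to transverse
foliations $\CF^s$ and $\CF^u$ of $B$ which meet along the orbits. If
$\epsilon$ is smaller than the injectivity radius of $B$, then two paths
which stay $\epsilon$--close in $B$ have lifts which stay
$\epsilon$--close in $\Omega$. So (A2) follows from $(*)$.

To prove (A1), take lines $\ell,\ell'$ with the same forward endpoint
$\eta$, and shift the parameter of $\ell'$ so that
$b_\eta(\ell(0))=b_\eta(\ell'(0))$. Given $t_k\to+\infty$, choose
$\gamma_k\in\Gamma$ with $\gamma_k\ell(t_k)$ bounded. The distance
$d(\ell(t),\ell'(t))$ is bounded for $t\ge0$. So along a subsequence the
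lines $\gamma_k\ell(\,\cdot+t_k)$ and $\gamma_k\ell'(\,\cdot+t_k)$
converge to two parallel lines. The Busemann function of their forward
endpoint takes the same value on both at time $0$, so they have the same
image under $\pi$. Since the sequence $t_k$ was arbitrary, the distance
in $B$ between $\phi_t\pi(\ell)$ and $\phi_t\pi(\ell')$ tends to zero.

For lines with the same backward endpoint $\xi$, normalize with $b_\xi$
instead and let $t_k\to-\infty$. The two limit lines bound a possibly
degenerate flat strip \cite[II.2.13]{BH}, on which the Busemann
functions of the two endpoints have constant sum. So again the limits
have the same image under $\pi$. This proves (A1).

Finally, a non-elementary hyperbolic group has a dense orbit in the
space of pairs of distinct boundary points \cite[\S8.2]{Gromov}. The
corresponding orbit of $\phi$ is dense in $B$.
\medskip

\noindent\textbf{Step 4.} No finite cover has a smooth model.
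\medskip

As $\Omega$ is simply connected, every connected finite cover of $B$ has
the form $B'=\Omega/\Gamma'$ with $\Gamma'$ of finite index in $\Gamma$.
Suppose that the flow on $B'$ is orbit equivalent to a smooth Anosov
flow. Transport the latter by the orbit equivalence and lift it to
$\Omega$. We get a smooth structure, a Riemannian metric and an Anosov
flow $\psi$ on $\Omega$, all invariant under $\Gamma'$, such that $\psi$
has the same oriented orbits as $\phi$.

Let $W^u(a)$ be the strong unstable manifold of $a\in\Omega$. By $(*)$,
the coordinate $\xi$ is constant on $W^u(a)$. Moreover, $W^u(a)$ meets
each orbit at most once. Indeed, suppose that it contains both $a'$ and
$\psi_t(a')$ with $t\ne0$. Then the displacement of $\psi_{-s}(a')$
under $\psi_t$ tends to zero as $s\to+\infty$. By cocompactness $\psi_t$
fixes a point of $\Omega$, which is impossible since all orbits in
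$\Omega$ are lines.

It follows that $\eta\colon W^u(a)\to\partial X$ is injective. By
invariance of domain, $E^u$ has rank at most $n-1$. The same holds for
$E^s$. The two ranks add up to $2n-2$, so both are equal to $n-1$.

By the stable manifold theorem \cite{HPS}, the local unstable manifolds
form a continuous family of disks. That is, there is a continuous
$\Gamma'$--equivariant map $e$ from a neighborhood of the zero section
of $E^u$ to $\Omega$ which sends $0_a$ to $a$ and embeds a disk of
$E^u_a$ into $W^u(a)$. The map
\[w\in E^u_a\ \longmapsto\ \big(a,\eta(e(w))\big)\in\Omega\times\partial X\]
is continuous, equivariant and injective near the zero section, so it is
an open embedding there by invariance of domain. Taking the product with
$X$ and dividing by $\Gamma'$, we obtain an isomorphism of microbundles
over $\Omega_{\Gamma'}=(X\times\Omega)/\Gamma'$ between the pullback of
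the vector bundle $E^u$ and the pullback of $\nu(\partial X)$ under
$\eta$. By Lemma~\ref{infinity}, the class $\theta(\tau_M)$ therefore
pulls back to zero on $\Omega_{\Gamma'}$.

By Proposition~\ref{manifold}(c), the map $j\colon Y\to M$ lifts to
$X/\Gamma'$. It lifts further to $\Omega_{\Gamma'}$, because the fiber
$\Omega$ is $(n-2)$--connected and $\dim Y\le n-1$. Hence
$j^*\theta(\tau_M)=0$, and so $j^*\bar\theta(\tau_M)=0$. This
contradicts Proposition~\ref{manifold}(b), and Theorem~\ref{flows} is
proved.\qed

\subsection*{A remark on finite covers}
The complex $Q$ was used only to obtain Proposition~\ref{manifold}(c).
If we take $K=Y$ in Section~\ref{construction}, the same proofs give
Theorem~\ref{flows} for the flow $\phi$ itself and Theorem~\ref{actions}
for $\Gamma'=\Gamma$. In particular, the negative answer to the
smoothing problem does not depend on the preprints \cite{OpenAI,ST}.

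\end{document}
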